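\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\vf}{\mathbf f}
\newcommand{\vv}{\mathbf v}
\newcommand{\V}{\mathsf V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Products of two primes in all residue classes]
{Products of two primes in all residue classes to almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
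We show that, for all but $O(Q\log\log Q/\log Q)$ moduli $q\le Q$, every
reduced residue class modulo $q$ contains a product of two primes
$p_1,p_2\le q$. This proves a conjecture of P.~Erd\H{o}s, A.~M.~Odlyzko and
A.~S\'ark\"ozy (1987) for almost all moduli. We derive it from a new bound on
balanced bilinear sums in arithmetic progressions, which is uniform in the
residue class. The same bound settles a problem left open by J.~Maynard
(2020): for smooth moduli, the Bombieri--Vinogradov theorem holds beyond the
level $x^{1/2}$, with both the maximum over all residue classes and the saving
of an arbitrary power of $\log x$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
For an integer $q\ge 1$ we write $\Z_q=\Z/q\Z$ and denote by $\Z_q^*$ its group
of units. Given $a\in\Z_q^*$ and $x\ge 2$, we consider the number
$$
R(x;q,a)=\#\{(p_1,p_2):~p_1,p_2\le x,\ p_1p_2\equiv a \pmod q\},
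$$
where $p_1$ and $p_2$ are primes.

Erd\H{o}s, Odlyzko and S\'ark\"ozy~\cite{EOS} have put forward the conjecture
that
\begin{equation}\label{eq:EOS}
R(q;q,a)>0\qquad\text{for all } a\in\Z_q^*,
\end{equation}
provided that $q$ is large. First posed for prime $q$, it is now studied for
arbitrary moduli, see~\cite{Banks,BaSh,FKS}. It is a multiplicative analogue of
the binary Goldbach problem, and it is open even under the Generalised Riemann
Hypothesis (GRH). Indeed, if the congruence is detected by characters and their
contributions are bounded in absolute value, then by the Parseval identity the
resulting error term exceeds the main term.

A similar barrier arises in the distribution of primes in progressions. Let
$$
E(x;q)=\max_{a\in\Z_q^*}\Biggl|\sum_{\substack{n\le x\\ n\equiv a \bmod q}}
\Lambda(n)-\frac{x}{\varphi(q)}\Biggr|.
$$
By the {\it Bombieri--Vinogradov theorem\/}, for any $A>0$ we have
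\begin{equation}\label{eq:BV}
\sum_{q\in\cQ}E(x;q)\ll x(\log x)^{-A}
\end{equation}
when $\cQ$ is the set of all $q\le x^{1/2}(\log x)^{-B}$, with a suitable
$B=B(A)$. One would like to have~\eqref{eq:BV} for moduli up to
$x^{1/2+\delta}$, at least for those which factor conveniently.

Both questions lead to bilinear sums over solutions to $mn\equiv a\pmod q$, in
which $m$ and $n$ are of about the same size and do not exceed $q$. Here we
estimate such sums for {\it almost all\/} $q$ and {\it all\/} $a$.

\subsection{Previous results}
Under the GRH, the number of classes $a$ violating~\eqref{eq:EOS} is
$O((\log q)^5)$ for prime $q$, see~\cite{EOS}. Banks and
Shparlinski~\cite{BaSh} have recently reduced this to $O((\log q)^3)$ for any
$q$. Unconditionally, they show that almost all classes are represented when
$q$ is a large power of a fixed prime. Friedlander, Kurlberg and
Shparlinski~\cite{FKS} have treated the problem on average over both $q$
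and~$a$.

For an arbitrary large $q$ the strongest results are due to Matom\"aki and
Ter\"av\"ainen~\cite{MT1}: at least $(2/3+o(1))\varphi(q)$ classes are
represented, and if $q$ is cube-free then all classes are represented by
products of {\it three\/} primes up to $q$. See also~\cite{KMT} for the ternary
problem, and Banks~\cite{Banks} for a random model and a survey.

To represent all classes by two primes for almost all $q$, one can use the
bilinear form of the Bombieri--Vinogradov theorem (Lemma~\ref{lem:BV} below).
However, this requires primes as large as $q(\log q)^B$. We are not aware of any
earlier proof of~\eqref{eq:EOS} for an infinite set of moduli, even under the
GRH. As a special case of Theorem~\ref{thm:primes} we obtain
\begin{equation}\label{eq:main}
\#\{q\le Q:~\text{\eqref{eq:EOS} fails}\}\ll Q\,\frac{\log\log Q}{\log Q}.
\end{equation}

We now turn to~\eqref{eq:BV}. Bombieri, Friedlander and Iwaniec~\cite{BFI} go
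beyond $x^{1/2}$ for a fixed residue $a$. Zhang~\cite{Zhang} and the Polymath
project~\cite{Poly} allow any integer $a$ when the moduli are smooth, but this
integer must be the same for all moduli.

The first results with a maximum over $a$ for each modulus are due to
Maynard~\cite{May}. For moduli up to $x^{1/2+\delta}$ with suitable divisors he
gives three estimates. The first saves only a factor $O(\delta)$, the second
restricts the residue classes, and the third concerns a minorant of the primes.
As explained in~\cite[Sections~2 and~5]{May}, what is missing for~\eqref{eq:BV}
itself is a uniform estimate for convolutions of two sequences of length close
to $x^{1/2}$. Theorem~\ref{thm:bilin} provides such an estimate.

\subsection{Set-up}
For a finitely supported sequence $f$ we define
$$
\Delta(f;q)=\max_{a\in\Z_q^*}\Biggl|\sum_{n\equiv a\bmod q}f(n)
-\frac1{\varphi(q)}\sum_{\gcd(n,q)=1}f(n)\Biggr|.
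$$
We write $\alpha*\beta$ for the Dirichlet convolution and $\tau$ for the divisor
function.

A sequence $\alpha$ supported on $[1,M]$ satisfies the {\it Siegel--Walfisz
condition\/} if for every $C>0$ and all $k,t\ge 1$ we have
$$
\Delta(\alpha^{(t)};k)\ll_C\tau(t)^{O(1)}M(\log M)^{-C},
$$
where $\alpha^{(t)}$ is the restriction of $\alpha$ to the integers coprime to
$t$. The indicator function of the primes up to $M$ is an example.

Finally, let $\cQ(Q,Y)$ be the set of $q\le Q$ which can be written as
\begin{equation}\label{eq:rs}
q=rs,\qquad \gcd(r,s)=1,\qquad s\text{ squarefree},\qquad
Y\le s\le Q^{10^{-8}}.
\end{equation}
If $Y=Q^{o(1)}$ then this set contains almost all $q\le Q$.

\subsection{New results}
We begin with the general bound.

\begin{theorem}\label{thm:bilin}
For any $A>0$ there is $B\ge 1$ with the following property. Let $Q\ge 3$,
$Z\ge 1$ and $Q/Z\le M,N\le QZ$. Let $\alpha$ and $\beta$ be supported on
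$[1,M]$ and $[1,N]$ respectively, with
$$
|\alpha_n|,\,|\beta_n|\le\min\{Z,\tau(n)^A\},
$$
and let $\alpha$ satisfy the Siegel--Walfisz condition. Then for
$Y=Z^{1400}(\log Q)^B$ we have
$$
\sum_{q\in\cQ(Q,Y)}\Delta(\alpha*\beta;q)\ll MN(\log Q)^{-A}.
$$
\end{theorem}

For primes this gives an asymptotic formula.

\begin{theorem}\label{thm:primes}
Let $A>0$ be fixed, $Q\ge 3$, $1\le Z\le Q^{1/2}$ and $x=Q/Z$. Then, for all but
$$
O\left(Q\,\frac{\log (Z\log Q)}{\log Q}\right)
$$
moduli $q\le Q$, we have
$$
R(x;q,a)=\frac{\pi(x)^2}{\varphi(q)}\left(1+O\left((\log Q)^{-A}\right)\right)
\qquad\text{for all } a\in\Z_q^*.
$$
\end{theorem}

Taking $Z=2$ and summing over dyadic ranges of $q$, we obtain~\eqref{eq:main}.
One can also go below the conjectured range. With $Z=2Q^{\delta}$ we see that
the primes up to $q^{1-\delta}$ suffice, except for a set of moduli of upper
density $O(\delta)$.

Our second application is to~\eqref{eq:BV}. As usual, an integer is called
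{\it $y$-smooth\/} if it has no prime divisor greater than $y$.

\begin{theorem}\label{thm:smooth}
Let $\delta_0=10^{-14}$. For any $A>0$ we have
$$
\sum_{\substack{q\le x^{1/2+\delta_0}\\ q\ \mathrm{is}\
x^{\delta_0}\text{-}\mathrm{smooth}}}E(x;q)\ll x(\log x)^{-A}.
$$
\end{theorem}

We briefly describe the proof of Theorem~\ref{thm:bilin}. We fix $r$
in~\eqref{eq:rs} and average only over $s$. As in~\cite{May,Poly,Zhang}, the
Cauchy--Schwarz inequality leads to pairs of congruences
$$
mn\equiv a_s\pmod {rs},\qquad m'n\equiv a_t\pmod{rt}.
$$
We group the solutions by the common value $w$ of $ma_t$ and $m'a_s$ modulo
$r$, thus attaching each of $m$ and $m'$ to the {\it other\/} modulus. This
splits the sum into small Hermitian forms, one for each $w\in\Z_r^*$, whose
norms we bound on average by the trace method. The passage to small pieces is in
the spirit of the method of Garland~\cite{Gar} and of the work of
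Chung~\cite{Chung} on cycles in hypercubes.

Two further ingredients are needed. Lemma~\ref{lem:max} bounds short Kloosterman
sums for almost all intervals and all coefficients. Lemma~\ref{lem:cycles} shows
that, however the residues $a_s$ are chosen, very few terms of the trace survive
the averaging over $w$.

\section{Preparations}

\subsection{Notation and conventions}
The constants implied by $O$ and $\ll$ may depend on the fixed parameters $A$,
$\ell$, $\eps$ and on the constants in the Siegel--Walfisz condition. We write
$n\sim N$ for $N<n\le 2N$. The letter $p$ denotes a prime, and $\omega(q)$ is
the number of prime divisors of $q$.

We put $\e(z)=\exp(2\pi iz)$ and $\e_q(z)=\e(z/q)$. Inverses in the argument of
$\e_q$ are taken modulo $q$, and a bar always means complex conjugation. The
Ramanujan sums are
\begin{equation}\label{eq:Ram}
c_d(k)=\sum_{h\in\Z_d^*}\e_d(hk)=\sum_{g\mid\gcd(d,k)}g\,\mu(d/g).
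\end{equation}
For a rational $\xi$ with denominator coprime to $r$, we denote by $[\xi]$ its
image in $\Z_r$. We repeatedly use the bound $\tau(n)=n^{o(1)}$ and the
inequality
\begin{equation}\label{eq:gcd}
\sum_{1\le n\le X}\gcd(n,D)\le X\tau(D).
\end{equation}

\subsection{Mean value theorems}
We need the Bombieri--Vinogradov theorem for convolutions.

\begin{lemma}\label{lem:BV}
For any $A>0$ there is $B_0=B_0(A)$ with the following property. Let $\alpha$
and $\beta$ be supported on $[1,M]$ and $[1,N]$, where $M,N\ge (MN)^{1/4}$.
Suppose that $|\alpha_n|,|\beta_n|\le\tau(n)^A$ and that $\alpha$ satisfies the
Siegel--Walfisz condition. Then, uniformly in $\beta$,
$$
\sum_{k\le (MN)^{1/2}(\log MN)^{-B_0}}\tau(k)\Delta(\alpha*\beta;k)
\ll MN(\log MN)^{-A}.
$$
\end{lemma}

Without the weight $\tau(k)$ this is classical, see~\cite[Theorem~0]{BFI}
or~\cite[Theorem~17.4]{IK}. The weight is inserted by the Cauchy--Schwarz
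inequality, since
$\Delta(\alpha*\beta;k)\ll MN(\log MN)^{O(1)}/k$ by~\cite{Shiu}.

The next two lemmas are used only for Theorem~\ref{thm:smooth}. We call a
sequence {\it divisor-bounded\/} if it is bounded by a fixed power of $\tau$. A
{\it smooth weight of length $N$\/} is a sequence $\Psi(n/N)$, where $\Psi$ is
supported on $[1,2]$ and $\Psi^{(j)}\ll((j+1)\log x)^{Cj}$ for a fixed $C$ and
all $j\ge 0$. We say that $f$ is
\begin{itemize}
\item of type $\mathrm{I}(\nu)$ if $f=\alpha*\psi$, where $\psi$ is a smooth
weight of length $N\asymp x^{1-\nu}$;
\item of type $\mathrm{II}(\nu)$ if $f=\alpha*\beta$, where $\alpha$ satisfies
the Siegel--Walfisz condition, and $\beta$ is divisor-bounded and supported on
$n\sim N$ with $N\asymp x^{1-\nu}$;
\item of type $\mathrm{III}(\nu)$ if $f=\alpha*\psi_1*\psi_2*\psi_3$, where
$\psi_i$ are smooth weights of lengths $N_i$ with $N_1N_2N_3\asymp x^{1-\nu}$.
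\end{itemize}
In all three cases $\alpha$ is divisor-bounded and supported on $m\sim x^\nu$.

The following estimates are due to Maynard~\cite[Propositions~5.1, 5.2
and~5.4]{May}. As noted there, $\varpi$ need not be positive.

\begin{lemma}\label{lem:May}
Fix $A>0$ and a sufficiently small $\eps>0$. Let
$\gamma_1+\ldots+\gamma_k=1/2+\varpi$ with $\gamma_i>0$. Then
$$
\sum_{q_1\sim x^{\gamma_1}}\ldots\sum_{q_k\sim x^{\gamma_k}}
\Delta(f;q_1\cdots q_k)\ll x(\log x)^{-A}
$$
in each of the following cases:
\begin{itemize}
\item[(i)] $k=2$, $f$ is of type $\mathrm{II}(\nu)$ and
\begin{gather*}
6\varpi+\eps\le\gamma_2\le \tfrac1{10}-3\varpi-\eps,\\
\gamma_1+2\varpi+\eps\le\nu\le \tfrac12-3\varpi-\eps;
\end{gather*}
\item[(ii)] $k=3$, $f$ is of type $\mathrm{II}(\nu)$ and
\begin{gather*}
\gamma_2+6\varpi+\eps\le\gamma_3\le\tfrac1{10}-\tfrac35\gamma_2-3\varpi-\eps,\\
\max\left\{\gamma_1+2\varpi,\ \gamma_2+\gamma_3+\tfrac14+\tfrac{13}2\varpi\right\}
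+\eps<\nu<\tfrac12-\gamma_2-3\varpi-\eps;
\end{gather*}
\item[(iii)] $k=2$, $f$ is of type $\mathrm{III}(\nu)$ and
$$
\nu\le\min\left\{\gamma_2-4\varpi,\ \tfrac12\gamma_1-2\varpi\right\}-\eps.
$$
\end{itemize}
\end{lemma}

We also recall the decomposition of $\Lambda$ from~\cite[Section~3]{Poly}. It
combines the Heath-Brown identity of order $10$ with a smooth partition of
unity, which we choose as in~\cite[Section~6]{May}, and with the combinatorial
result~\cite[Lemma~3.1]{Poly}, in which we take $\sigma=0.101$.

\begin{lemma}\label{lem:HB}
For any $A>0$, the restriction of $\Lambda$ to $(x,2x]$ is the sum of a sequence
$f_0$ with
$$
\sum_{q\le x^{2/3}}\Delta(f_0;q)\ll x(\log x)^{-A}
$$
and of a linear combination of $(\log x)^{O(1)}$ sequences, with coefficients
bounded by $(\log x)^{O(1)}$. Each of these sequences is of type
$\mathrm I(\nu)$ with $\nu\le 2/5$, of type $\mathrm{II}(\nu)$ with
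$0.398\le\nu\le 1/2+o(1)$, or of type $\mathrm{III}(\nu)$ with $\nu\le 1/10$.
\end{lemma}

This decomposition does not involve the residue class. The sequence $f_0$ is
supported near $x$ and $2x$, and is estimated trivially in each progression.

\subsection{Completion to Kloosterman sums}
Let $r\ge 2$ and let $J$ be a finite interval of at least $r$ consecutive
integers. For $y\in\Z_r$ we denote by $n(y)$ the least element of $J$ in the
class $y$.

\begin{lemma}\label{lem:complete}
Let $\Theta_1,\ldots,\Theta_\ell:\Z\to\C$ be bounded by $1$ and periodic, each
with a period at most $T^2$. Let $d_1,\ldots,d_\ell\in\Z_r$, and let
$\varkappa\in\Z_r$ have additive order $g$. Then
$$
\sum_{w\in\Z_r^*}\e_r(\varkappa w)\prod_{j=1}^\ell
\Theta_j\left(n(d_jw^{-1})\right)\ll r(T\log r)^\ell g^{-1/3}.
$$
\end{lemma}

\begin{proof}
By the Parseval identity, $\Theta_j(n)$ is a linear combination of functions
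$\e(\vartheta n)$ with coefficients of total modulus at most $T$. Since $n(y)$
runs through $r$ consecutive integers, the Fourier coefficients of
$y\mapsto\e(\vartheta n(y))$ on $\Z_r$ are normalised geometric sums, of total
modulus $O(\log r)$. Hence our sum is a linear combination of the sums
$$
\sum_{w\in\Z_r^*}\e_r(\varkappa w+bw^{-1}),\qquad b\in\Z_r,
$$
with coefficients of total modulus $O((T\log r)^\ell)$. Put
$r'=r/\gcd(\varkappa,b,r)$, so that $r'\ge g$. Each of these sums is
$\varphi(r)/\varphi(r')$ times a Kloosterman sum modulo $r'$. By the Weil
bound~\cite[Corollary~11.12]{IK}, its modulus is at most
$$
\frac{\varphi(r)}{\varphi(r')}\tau(r')\sqrt{r'}\ll rg^{-1/3},
$$
and the result follows.
\end{proof}

\subsection{Large values of short Kloosterman sums}
For $\eta,y\in\Z_q$ we put $f_q(\eta,y)=\e_q(\eta y^{-1})$ if $y\in\Z_q^*$, and
$f_q(\eta,y)=0$ otherwise. Clearly
\begin{equation}\label{eq:homog}
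f_q(d\eta,dy)=f_q(\eta,y),\qquad d\in\Z_q^*.
\end{equation}
We first bound a moment of the sums
$$
W(\eta,y)=\sum_{v=1}^Lf_q(\eta,y+v).
$$

\begin{lemma}\label{lem:moment}
For a squarefree $q$ and an integer $L\ge 1$ we have
$$
\sum_{\eta,y\in\Z_q}|W(\eta,y)|^{16}\le\left(q^2L^8+qL^{16}\right)q^{o(1)}.
$$
\end{lemma}

\begin{proof}
Let $\chi_i=1$ for $1\le i\le 8$ and $\chi_i=-1$ for $9\le i\le 16$. By
orthogonality, the sum is $q$ times the number of solutions to
\begin{equation}\label{eq:recip}
\sum_{i=1}^{16}\chi_i(y+v_i)^{-1}\equiv 0\pmod q
\end{equation}
with $1\le v_i\le L$ and $y+v_i\in\Z_q^*$. Put $\sigma_k=\sum_i\chi_iv_i^k$. We
recall that the first $k$ power sums of $k$ numbers determine them up to order.
Thus $O(L^8)$ tuples $(v_i)$ have $\sigma_1=\ldots=\sigma_8=0$, and they give
$O(qL^8)$ solutions.

For any other tuple, let $k\le 8$ be the least index with $\sigma_k\ne0$. The
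expansion at infinity
$$
\sum_{i=1}^{16}\frac{\chi_i}{X+v_i}=\sum_{j\ge 1}(-1)^j\sigma_jX^{-j-1}
$$
shows that this rational function is nonzero modulo any prime $p\nmid\sigma_k$.
Hence~\eqref{eq:recip} holds for at most $16^{\omega(q)}\gcd(\sigma_k,q)$ values
of $y$.

Given $k$ and the value of $\sigma_k$, there are $O(L^{16-k})$ such tuples,
because $v_{k+1},\ldots,v_{16}$ determine $v_1,\ldots,v_k$ up to order. Summing
over $0<|\sigma_k|\le 8L^k$ by~\eqref{eq:gcd}, we obtain at most
$L^{16}q^{o(1)}$ further solutions.
\end{proof}

We now pass from this mean value to a bound for almost all intervals and all
coefficients. The argument uses shifts by products, which go back to Vinogradov
and Burgess~\cite{Bur} and have been applied to Kloosterman sums by Friedlander
and Iwaniec~\cite{FI}. Define
$$
\cM_q(x;U)=\max_{\eta\in\Z_q^*}\left|\sum_{u=0}^{U-1}f_q(\eta,x+u)\right|.
$$

\begin{lemma}\label{lem:max}
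For a squarefree $q$ and an integer $U\ge1$ with $U^2<q\le 16U^2$ we have
$$
\frac1q\sum_{x\in\Z_q}\cM_q(x;U)\ll U^{1-1/40}.
$$
\end{lemma}

\begin{proof}
We may assume that $U$ is large. Let $\cX$ be the set of integers $x\in[0,q)$ in
a given class modulo $U$, so that $\#\cX\ll U$. There are $U$ such classes, so
it is enough to show that
\begin{equation}\label{eq:X}
\sum_{x\in\cX}\cM_q(x;U)\le U^{2-1/36+o(1)}.
\end{equation}

Let $\eta_x$ attain the maximum in $\cM_q(x;U)$. Put $L=\lfloor U^{1/4}\rfloor$
and let $\cP$ be the set of primes $p\le U^{13/18}$ with $p\nmid q$. Its
cardinality is $P=U^{13/18+o(1)}$. Replacing $u$ by $u+pv$, with $p\in\cP$ and
$1\le v\le L$, changes the sum over $u$ by $O(U^{35/36})$. Averaging over $p$
and $v$ and using~\eqref{eq:homog}, we derive
\begin{equation}\label{eq:shift}
\sum_{x\in\cX}\cM_q(x;U)\le\frac1{PL}\sum_{\eta,y\in\Z_q}H(\eta,y)|W(\eta,y)|
+O(U^{2-1/36}),
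\end{equation}
where $H(\eta,y)$ is the number of triples $(x,u,p)$ with
$$
\eta_xp^{-1}\equiv\eta,\qquad (x+u)p^{-1}\equiv y\pmod q.
$$

Clearly $\sum H(\eta,y)\ll U^2P$. The sum $\sum H(\eta,y)^2$ counts the
solutions to
$$
\eta_xp'\equiv\eta_{x'}p,\qquad (x+u)p'\equiv(x'+u')p\pmod q.
$$
The integers $x+u$ are distinct and lie in $[0,2q)$, so there are $O(U^2P)$
solutions with $p=p'$.

Now let $p\ne p'$. The pair $(x,x')$ determines $p/p'$ modulo $q$. Since a
product of two elements of $\cP$ is less than $q$, it determines $p$ and $p'$
themselves. After this, $u$ determines $u'$. Therefore
$\sum H(\eta,y)^2\ll U^3$.

Since $q\ll L^8$, the H\"older inequality and Lemma~\ref{lem:moment} bound the
first term on the right-hand side of~\eqref{eq:shift} by
$$
\frac{U^{o(1)}}{PL}(U^2P)^{7/8}(U^3)^{1/16}(U^2L^{16})^{1/16}
=U^{33/16+o(1)}P^{-1/8}=U^{2-1/36+o(1)}.
$$
This proves~\eqref{eq:X}.
\end{proof}

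\subsection{Counting resonant cycles}
We first show that all small solutions of a linear congruence satisfy one linear
equation of small height.

\begin{lemma}\label{lem:lift}
Let $b_1,\ldots,b_n\in\Z_r^*$ and $H\ge 1$, with $n!H^n<r$. There are integers
$y_1,\ldots,y_n$ with $0<|y_1|\le n!H^n$ such that $\sum_i y_iz_i=0$ for all
integers $z_i$ with
$$
\sum_{i=1}^n b_iz_i\equiv 0\pmod r,\qquad |z_1|,\ldots,|z_n|\le H.
$$
\end{lemma}

\begin{proof}
Let $\mathbf z_1,\ldots,\mathbf z_k$ be a maximal linearly independent set of
such solutions, and let $\mathbf u=(1,0,\ldots,0)$.

Suppose that $\mathbf u$ lies in their span. By the Cramer rule, $D\mathbf u$ is
then an integer combination of the $\mathbf z_i$ for some nonzero minor $D$ of
their matrix. Hence $Db_1\equiv0\pmod r$, which is impossible as
$0<|D|\le n!H^n<r$.

We can therefore complete $\mathbf u,\mathbf z_1,\ldots,\mathbf z_k$ to a basis
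of $\mathbb Q^n$ by standard basis vectors. Replacing $\mathbf u$ by a variable
vector in the determinant of this basis, we obtain the required linear form.
\end{proof}

Let $S\ge2$ be an integer, let $\cS$ be a set of integers $s\sim S$ coprime to
$r$, and let $b_s\in\Z_r^*$ be given for each $s\in\cS$. Fix $\ell\ge 3$. By a
{\it cycle\/} we mean a sequence of triples of integers $(s_j,h_j,k_j)$, indexed
by $j$ modulo $\ell$, such that
$$
s_j\in\cS,\qquad 1\le h_j<s_{j+1},\qquad 1\le k_j<s_{j-1},\qquad
|\zeta_j|<1/S,
$$
where
$$
\zeta_j=\frac{k_j}{s_{j-1}}-\frac{h_j}{s_{j+1}}.
$$
Once the $s_i$ and $k_j$ are given, there are at most four choices for $h_j$. In
particular, there are $O(S^{2\ell})$ cycles.

We call a cycle {\it resonant\/} if the element
\begin{equation}\label{eq:kappa}
\varkappa=\sum_{j=1}^\ell b_{s_j}[\zeta_j]\in\Z_r
\end{equation}
has additive order at most $S^{9\ell}$.

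\begin{lemma}\label{lem:cycles}
If $r\ge S^{21\ell^2}$, then there are at most $S^{\ell+2+o(1)}$ resonant cycles
as $S\to\infty$, uniformly in $r$ and the $b_s$.
\end{lemma}

\begin{proof}
Let $2\le j\le\ell-1$. We apply Lemma~\ref{lem:lift} to
$b_{s_{j+1}},\ldots,b_{s_\ell}$ with $H=S^{20\ell}$. This gives integers
$y_{j+1},\ldots,y_\ell$, which depend only on $s_{j+1},\ldots,s_\ell$. Put
$$
D_j=|y_{j+1}|\,s_1s_{j+1}\cdots s_\ell.
$$
Then $1\le D_j\le S^{O(1)}$, and $D_j$ does not depend on $s_2,\ldots,s_j$.

Consider two resonant cycles $(s_i,h_i,k_i)$ and $(s_i,h_i',k_i')$ with the same
$s_1,\ldots,s_\ell$, which agree for $1\le i\le j$. Let $g$ and $g'$ be the
orders of the corresponding elements~\eqref{eq:kappa}. The integers
$$
z_i=gg's_1\cdots s_\ell(\zeta_i-\zeta_i'),\qquad j<i\le\ell,
$$
satisfy $|z_i|\le H$ and $\sum_{i>j}b_{s_i}z_i\equiv0\pmod r$. Therefore
$$
\sum_{i=j+1}^\ell y_i\left(\frac{k_i-k_i'}{s_{i-1}}-\frac{h_i-h_i'}{s_{i+1}}\right)=0.
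$$
Apart from $(k_{j+1}-k_{j+1}')/s_j$, every fraction here has one of
$s_1,s_{j+1},\ldots,s_\ell$ as its denominator. Multiplying by their product, we
see that
$$
s_j\mid D_j(k_{j+1}-k_{j+1}').
$$
Thus, given $s_1,\ldots,s_\ell$ and the first $j$ pairs $(h_i,k_i)$ of a
resonant cycle, there are at most $4\gcd(s_j,D_j)$ choices for the next pair.

There are $O(S^2)$ choices for the first two pairs. Hence the number of resonant
cycles is
$$
O\Biggl(S^2\sum_{s_1,\ldots,s_\ell\in\cS}\ \prod_{j=2}^{\ell-1}\gcd(s_j,D_j)\Biggr).
$$
We sum over $s_2,s_3,\ldots,s_{\ell-1}$ in this order. At each step the variable
occurs in only one of the remaining factors, so by~\eqref{eq:gcd} it contributes
at most $S^{1+o(1)}$. Summing trivially over $s_1$ and $s_\ell$ gives the
result.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem~\ref{thm:bilin}}
The main step is the following estimate, in which $r$ is fixed and the
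coefficients are arbitrary.

\begin{lemma}\label{lem:key}
Let $r$ and $S$ be positive integers with $\log r\le S\le r^{10^{-7}}$, and let
$\cS$ be the set of squarefree $s\sim S$ coprime to $r$. Let $\alpha$ and
$\beta$ be bounded by $1$ and supported on intervals $I$ and $J$, each of $rS$
consecutive integers. Then
$$
\sum_{s\in\cS}\max_{a\in\Z_{rs}^*}\Biggl|
\sum_{\substack{mn\equiv a\bmod r\\ \gcd(n,s)=1}}\alpha_m\beta_n
\frac{c_s(mn-a)}{s}\Biggr|\ll rS^{2-1/200}.
$$
\end{lemma}

We prove Lemma~\ref{lem:key} in Sections~\ref{sec:CS}--\ref{sec:trace}, where we
may assume that $S$ is large. Throughout, $\Z_s^*$ is represented by integers
from $[1,s-1]$, and $n(y)$ is as in Lemma~\ref{lem:complete}.

\subsubsection{Applying the Cauchy--Schwarz inequality}\label{sec:CS}
Let $\Sigma$ be the sum in Lemma~\ref{lem:key}, and let $a_s$ attain the maximum
for $s$. For some complex $\epsilon_s$ with $|\epsilon_s|=1$ we have
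$$
\Sigma=\sum_{n\in J}\beta_n\sum_{s\in\cS}\epsilon_sT_s(n),
$$
where $T_s(n)=0$ if $\gcd(n,rs)>1$, and otherwise
$$
T_s(n)=\frac1s\sum_{m\equiv a_sn^{-1}\bmod r}\alpha_m
\sum_{h\in\Z_s^*}\e_s\left(hr^{-1}(m-a_sn^{-1})\right).
$$
For $x\in\Z_r$ and a rational $\xi$ with denominator coprime to $r$ we put
$$
F_x(\xi)=\e_r(-x[\xi])\sum_{m\equiv x\bmod r}\alpha_m\e(\xi m/r).
$$
By the reciprocity relation $\e_s(kr^{-1})=\e_r(-ks^{-1})\e(k/(rs))$, for
$\gcd(n,rs)=1$ we have
\begin{equation}\label{eq:T}
T_s(n)=\frac1s\sum_{h\in\Z_s^*}F_{a_sn^{-1}}(h/s)\,
\e_s\left(-ha_s(rn)^{-1}\right).
\end{equation}

The elements of $J$ in a class $y$ modulo $r$ are $n(y)+ru$ with $0\le u<S$.
Hence the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Sigma^2\le rS\sum_{s,t\in\cS}\ \sum_{y\in\Z_r^*}
\epsilon_s\overline{\epsilon_t}\,C_{s,t}(y),
\end{equation}
where
$$
C_{s,t}(y)=\sum_{u=0}^{S-1}T_s(n(y)+ru)\overline{T_t(n(y)+ru)}.
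$$

The $S$ integers $n(y)+ru$ are distinct modulo $s$, and so are the $S$ elements
of $I$ in any class modulo $r$. Applying the Parseval identity twice, we obtain
$$
\sum_{u=0}^{S-1}|T_s(n(y)+ru)|^2\le
\frac1s\sum_{h\in\Z_s^*}|F_{a_sy^{-1}}(h/s)|^2\le S.
$$
In particular,
\begin{equation}\label{eq:triv}
|C_{s,t}(y)|\le S.
\end{equation}
On the other hand, by~\eqref{eq:T},
\begin{equation}\label{eq:C}
C_{s,t}(y)=\frac1{st}\sum_{\substack{h\in\Z_s^*\\ k\in\Z_t^*}}
K_{s,t}(h,k;n(y))F_{a_sy^{-1}}(h/s)\overline{F_{a_ty^{-1}}(k/t)},
\end{equation}
where
$$
K_{s,t}(h,k;z)=\sum_{u=0}^{S-1}f_s(-ha_sr^{-1},z+ru)\,f_t(ka_tr^{-1},z+ru).
$$

\subsubsection{Removing large Kloosterman sums}
The function
$$
K_{s,t}^*(z)=\max_{h\in\Z_s^*,\ k\in\Z_t^*}|K_{s,t}(h,k;z)|
$$
has period $st$ and is symmetric in $s$ and $t$. We claim that
\begin{equation}\label{eq:Kav}
\frac1{st}\sum_{z\in\Z_{st}}K_{s,t}^*(z)\ll S^{1-1/40}\gcd(s,t)^{1/40}.
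\end{equation}

Let $g=\gcd(s,t)$. If $g>S$ the claim is trivial. Otherwise put $q=st/g^2$ and
$U=\lfloor S/g\rfloor$. Then $q$ is squarefree and coprime to $g$, and
$U^2<q\le16U^2$.

Write $z\equiv rx\pmod{st}$. By the Chinese remainder theorem, the summand in
$K_{s,t}(h,k;z)$ is $f_q(\eta,x+u)$, for some $\eta\in\Z_q^*$, times a function
of $u$ which is bounded by $1$ and has period $g$. Splitting $u$ into classes
modulo $g$ and using~\eqref{eq:homog}, we get
$$
K_{s,t}^*(z)\le g+\sum_{u_0=0}^{g-1}\cM_q\left((x+u_0)g^{-1};U\right).
$$
Now~\eqref{eq:Kav} follows from Lemma~\ref{lem:max}.

Set $\lambda=S^{-3/200}$, and call a triple $(s,t,y)$ {\it bad\/} if
$K_{s,t}^*(n(y))>\lambda S$. As $y$ runs through $\Z_r$, the integer $n(y)$ runs
through $r\ge st$ consecutive integers. Also
$\sum_{s,t\sim S}\gcd(s,t)^{1/40}\ll S^2$. Hence, by~\eqref{eq:Kav}, the number
of bad triples is
$$
O(rS^{2-1/40}\lambda^{-1})=O(rS^{2-1/100}).
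$$
We estimate their contribution to~\eqref{eq:CS} by~\eqref{eq:triv}.

To handle the other triples we define
$$
\widetilde K_{s,t}(h,k;z)=
\begin{cases}
K_{s,t}(h,k;z)/(st),&\text{if } K_{s,t}^*(z)\le\lambda S,\\
0,&\text{otherwise}.
\end{cases}
$$
This function has period $st$ in $z$, and
\begin{equation}\label{eq:Ktilde}
|\widetilde K_{s,t}(h,k;z)|\le\lambda/S,\qquad
\widetilde K_{t,s}(k,h;z)=\overline{\widetilde K_{s,t}(h,k;z)}.
\end{equation}

Let $b_s=a_s^{-1}\in\Z_r^*$. For each pair $(s,t)$ we make the change of
variable
$$
y=a_sa_tw^{-1},\qquad w\in\Z_r^*,
$$
under which $a_sy^{-1}=wb_t$ and $a_ty^{-1}=wb_s$. From~\eqref{eq:CS}
and~\eqref{eq:C} we conclude that
\begin{equation}\label{eq:Sigma}
\Sigma^2\ll r^2S^{4-1/100}+rS\sum_{w\in\Z_r^*}|\Omega(w)|,
\end{equation}
where
\begin{align*}
\Omega(w)=\sum_{s,t\in\cS}\ \sum_{\substack{h\in\Z_s^*\\ k\in\Z_t^*}}
&\widetilde K_{s,t}\left(h,k;n(a_sa_tw^{-1})\right)\\
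&\quad\times\overline{\epsilon_t}F_{wb_t}(h/s)\cdot
\epsilon_s\overline{F_{wb_s}(k/t)}.
\end{align*}

\subsubsection{Passing to operators}
Let $m_0$ be the midpoint of $I$ and put
$$
\phi(m)=\phi_0\left(\frac{m-m_0}{rS}\right),\qquad
\phi_0(v)=\left(\frac{\sin\pi v}{\pi v}\right)^2.
$$
Then $\phi\ge 4/\pi^2$ on $I$, and the Fourier transform of $\phi_0$ is
$\widehat\phi_0(\xi)=\max\{0,1-|\xi|\}$.

Fix $w\in\Z_r^*$. We work in the Hilbert space of square-summable functions on
the set
$$
\{(s,m)\in\cS\times\Z:~m\equiv wb_s\pmod r\}.
$$
Define $\vf(s,m)=\overline{\epsilon_s}\alpha_m\phi(m)^{-1/2}$ for $m\in I$, and
$\vf(s,m)=0$ otherwise, so that $\|\vf\|^2\ll S^2$. For $t\in\cS$ and a fraction
$\xi=h/s$ with $s\in\cS$ and $1\le h<s$, let $\vv_{t,\xi}$ be supported on the
pairs $(t,m)$ and given there by
$$
\vv_{t,\xi}(t,m)=\phi(m)^{1/2}\e_r(wb_t[\xi])\e(-\xi m/r).
$$
Then $\langle\vf,\vv_{t,\xi}\rangle=\overline{\epsilon_t}F_{wb_t}(\xi)$. Hence
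$\Omega(w)=\langle\V_w\vf,\vf\rangle$, where
$$
\V_w\mathbf u=\sum_{s,t\in\cS}\ \sum_{\substack{h\in\Z_s^*\\ k\in\Z_t^*}}
\widetilde K_{s,t}\left(h,k;n(a_sa_tw^{-1})\right)
\langle\mathbf u,\vv_{t,h/s}\rangle\,\vv_{s,k/t}.
$$
The operator $\V_w$ has finite rank, and it is self-adjoint
by~\eqref{eq:Ktilde}. So for any even $\ell\ge 2$ we have
\begin{equation}\label{eq:Omega}
|\Omega(w)|\ll S^2\|\V_w\|\le S^2\left(\Tr\V_w^\ell\right)^{1/\ell}.
\end{equation}

The vectors $\vv_{t,\xi}$ with different $t$ are orthogonal. For equal $t$, put
$\zeta=\xi-\xi'$. Poisson summation gives, for any integer $x$,
\begin{align*}
\sum_{m\equiv x\bmod r}&\phi(m)\e(-\zeta m/r)\\
&=S\sum_{j\in\Z}\widehat\phi_0(S(j+\zeta))\,\e(-m_0(j+\zeta)/r)\,\e_r(jx).
\end{align*}
Both $\xi$ and $\xi'$ lie in $[1/(2S),1-1/(2S)]$. Thus $|\zeta|\le1-1/S$, and
only $j=0$ contributes. Therefore
\begin{equation}\label{eq:Gram}
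\langle\vv_{t,\xi},\vv_{t,\xi'}\rangle=\e_r(wb_t[\zeta])\rho(\zeta),
\end{equation}
where $\rho(\zeta)=S\widehat\phi_0(S\zeta)\e(-m_0\zeta/r)$. Note that
$\rho(\zeta)$ does not depend on $w$, is at most $S$ in modulus, and vanishes
unless $|\zeta|<1/S$.

\subsubsection{Estimating the trace}\label{sec:trace}
We take $\ell=500$, so that $r\ge S^{21\ell^2}$. Expanding the trace and
using~\eqref{eq:Gram}, we obtain
\begin{align*}
\Tr\V_w^\ell=\sum_{(s_j,h_j,k_j)}&\e_r(\varkappa w)\prod_{j=1}^\ell\rho(\zeta_j)\\
&\times\prod_{j=1}^\ell
\widetilde K_{s_{j+1},s_j}\left(h_j,k_{j+1};n(a_{s_j}a_{s_{j+1}}w^{-1})\right).
\end{align*}
Here the sum is over the cycles with $h_j\in\Z_{s_{j+1}}^*$ and
$k_j\in\Z_{s_{j-1}}^*$, and $\varkappa$ is given by~\eqref{eq:kappa}.
By~\eqref{eq:Ktilde}, each term is at most $\lambda^\ell$ in modulus.

We now sum over $w\in\Z_r^*$. By Lemma~\ref{lem:cycles}, the resonant cycles
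contribute at most $r\lambda^\ell S^{\ell+2+o(1)}$ in total.

To each of the $O(S^{2\ell})$ other cycles we apply Lemma~\ref{lem:complete},
with $T=2S$ and $g>S^{9\ell}$. Since $\log r\le S$, such a cycle contributes
$$
O\left(r\lambda^\ell(S\log r)^\ell S^{-3\ell}\right)
=O\left(r\lambda^\ell S^{-\ell}\right).
$$
Hence
$$
\sum_{w\in\Z_r^*}\Tr\V_w^\ell\le r\lambda^\ell S^{\ell+2+o(1)}.
$$
By~\eqref{eq:Omega} and the H\"older inequality,
$$
\sum_{w\in\Z_r^*}|\Omega(w)|\le r\lambda S^{3+2/\ell+o(1)}
=rS^{3-11/1000+o(1)}\ll rS^{3-1/100}.
$$
Substituting this in~\eqref{eq:Sigma} we get $\Sigma^2\ll r^2S^{4-1/100}$, which
proves Lemma~\ref{lem:key}.

\subsubsection{Concluding the proof}
Put $\cL=\log Q$. We may assume that $Q$ is large. We may also assume that
$Z\le Q^{1/100}$, as otherwise $\cQ(Q,Y)$ is empty. With $B_0=B_0(A+2)$ from
Lemma~\ref{lem:BV}, we set
$$
Q_0=(MN)^{1/2}(\log MN)^{-B_0},\qquad B=B_0+1+200(A+2).
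$$
Note that $Q/Q_0\le Z\cL^{B_0+1}$.

For each $q\in\cQ(Q,Y)$ we fix one factorisation~\eqref{eq:rs}. For $a\in\Z_q^*$
we have
$$
\sum_{mn\equiv a\bmod q}\alpha_m\beta_n=\frac1s\sum_{d\mid s}G_{q,d}(a),
$$
where
$$
G_{q,d}(a)=\sum_{\substack{mn\equiv a\bmod r\\ \gcd(n,s)=1}}
\alpha_m\beta_nc_d(mn-a).
$$
The term subtracted in the definition of $\Delta(\alpha*\beta;q)$ is the average
of the first term over $a\in\Z_q^*$. Therefore
\begin{equation}\label{eq:split}
\sum_{q\in\cQ(Q,Y)}\Delta(\alpha*\beta;q)\le
\sum_{q\in\cQ(Q,Y)}\frac1s\sum_{d\mid s}\max_{a,a'\in\Z_q^*}
|G_{q,d}(a)-G_{q,d}(a')|.
\end{equation}

We first consider the terms with $rd\le Q_0$. By~\eqref{eq:Ram},
$$
G_{q,d}(a)=\sum_{g\mid d}g\,\mu(d/g)\sum_{mn\equiv a\bmod rg}
\alpha_m\beta^{(s/g)}_n,
$$
so the maximum in~\eqref{eq:split} is at most
$2\sum_{g\mid d}g\,\Delta(\alpha*\beta^{(s/g)};rg)$. Put $t=s/g$ and $k=rg$. The
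triple $(r,g,t)$ determines $q$ and leaves at most $\tau(t)$ choices for $d$. By
Lemma~\ref{lem:BV}, these terms contribute at most
$$
2\sum_{t\le Q}\frac{\tau(t)}t\sum_{k\le Q_0}\tau(k)\Delta(\alpha*\beta^{(t)};k)
\ll MN\cL^{-A}.
$$

For the terms with $rd>Q_0$ we write $s=dt$. Then $t<Q/Q_0$, and hence
$$
d\ge D_0=Z^{1399}\cL^{200(A+2)},\qquad d\le Q^{10^{-8}},\qquad
r>Q_0/d\ge Q^{1/2}.
$$
We fix $r$, $t$ and a power of two $S$, and collect the terms with $d\sim S$. If
there are any, then $S\ge D_0/2$, $rS\le Q$ and $\log r\le S\le r^{10^{-7}}$.

We cover each of $[1,M]$ and $[1,N]$ by $O(QZ/(rS))$ disjoint intervals of $rS$
integers. Applying Lemma~\ref{lem:key} to the corresponding pieces of $\alpha/Z$
and $\beta^{(t)}/Z$, we bound the collected terms by
$$
O\left(\frac{Z^2}t\left(\frac{QZ}{rS}\right)^2rS^{2-1/200}\right)
=O\left(\frac{Z^4Q^2}{rt}S^{-1/200}\right).
$$
Finally, we sum over $r,t\le Q$ and over $S$. Since $Q^2\le Z^2MN$, the total is
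$$
O\left(MNZ^6\cL^2D_0^{-1/200}\right)=O\left(MN\cL^{-A}\right).
$$
This proves Theorem~\ref{thm:bilin}.

\subsection{Proof of Theorem~\ref{thm:primes}}
Again let $\cL=\log Q$. We apply Theorem~\ref{thm:bilin} with $A+3$ in place of
$A$ and with $M=N=x$, taking both $\alpha$ and $\beta$ to be the indicator
function of the primes up to $x$. It shows that
\begin{equation}\label{eq:good}
\Delta(\alpha*\beta;q)\le x^2Q^{-1}\cL^{-A-2}
\ll\frac{\pi(x)^2}{\varphi(q)}\cL^{-A}
\end{equation}
for all but $O(Q/\cL)$ moduli $q\in\cQ(Q,Y)$. There are $\pi(x)+O(\cL)$ primes
$p\le x$ with $p\nmid q$, so~\eqref{eq:good} implies the desired asymptotic
formula.

It remains to count the integers $q\le Q$ outside $\cQ(Q,Y)$. We may assume that
$Y\le Q^{10^{-8}}$, since otherwise the theorem is trivial. Such an integer
either has no prime divisor in $[Y,Q^{10^{-8}}]$, or is divisible by $p^2$ for
some $p\ge Y$. By the upper bound sieve, see~\cite[Chapter~6]{IK}, their number
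is
$$
O\left(Q\,\frac{\log Y}{\log Q}+\frac QY\right)
=O\left(Q\,\frac{\log(Z\log Q)}{\log Q}\right),
$$
as required.

\subsection{Proof of Theorem~\ref{thm:smooth}}
Put $\delta=10^{-13}$, and let $\Lambda_x$ be the restriction of $\Lambda$ to
$(x,2x]$. It is enough to show that
\begin{equation}\label{eq:dyadic}
\sum_{\substack{q\le x^{1/2+\delta}\\ q\ \mathrm{is}\
x^{\delta}\text{-}\mathrm{smooth}}}\Delta(\Lambda_x;q)\ll x(\log x)^{-A}
\end{equation}
for every $A>0$. Indeed, in Theorem~\ref{thm:smooth} the integers
$n\le 2x^{1-\delta/2}$ can be estimated trivially. For $X\ge x^{1-\delta/2}$ we
have $X^{1/2+\delta}\ge x^{1/2+\delta_0}$ and $X^\delta\ge x^{\delta_0}$. So we
can apply~\eqref{eq:dyadic} to the remaining ranges $n\sim X$ with
$X=x/2,x/4,\ldots$, and then use the prime number theorem.

In~\eqref{eq:dyadic}, the moduli $q\le x^{1/2-\delta}$ are covered by the
Bombieri--Vinogradov theorem. The moduli whose squarefull part exceeds
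$x^\delta$ contribute at most $x^{1-\delta/2+o(1)}$, by the trivial bound
$\Delta(\Lambda_x;q)\le x^{1+o(1)}/q$. Let $\cQ$ be the set of the other moduli.
By Lemma~\ref{lem:HB} we need to show that, for every $A>0$,
\begin{equation}\label{eq:f}
\sum_{q\in\cQ}\Delta(f;q)\ll x(\log x)^{-A}
\end{equation}
for $f$ of each of the three types listed there.

Let $f$ be of type $\mathrm I(\nu)$. The sums of a smooth weight over any two
classes modulo $q$ differ by at most $(\log x)^{O(1)}$. Thus
$\Delta(f;q)\le x^{2/5+o(1)}$, and~\eqref{eq:f} follows.

Next we use Lemma~\ref{lem:May}, with $\eps\le\delta$. Since the moduli are
$x^\delta$-smooth, we can split off divisors of any prescribed sizes to within a
factor $x^\delta$. We then place the factors in dyadic ranges, which gives
$-2\delta\le\varpi\le\delta$. The table shows our choices of exponents, each up
to an error of at most $5\delta$.
$$
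\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
\text{Type of } f&\text{Range of }\nu&(\gamma_1,\ldots,\gamma_k)&\text{Case}\\
\hline
\mathrm{III}(\nu)&\nu\le 1/10&(1/3,\ 1/6)&\text{(iii)}\\
\mathrm{II}(\nu)&0.398\le\nu\le0.42&(0.397,\ 0.01,\ 0.093)&\text{(ii)}\\
\mathrm{II}(\nu)&0.42\le\nu\le 1/2-4\delta&(0.41,\ 0.09)&\text{(i)}
\end{array}
$$
In the last row we have $\nu\le 1/2-3\varpi-\eps$ because $\varpi,\eps\le\delta$.
All the other conditions of Lemma~\ref{lem:May} hold with a margin of more than
$10^{-4}$. This gives~\eqref{eq:f} in these cases.

There remains the balanced case, in which $f$ is of type $\mathrm{II}(\nu)$ with
$$
1/2-4\delta\le\nu\le1/2+o(1).
$$
Here we apply Theorem~\ref{thm:bilin} with $Q=x^{1/2+\delta}$ and
$Z=x^{6\delta}$. For large $x$, the lengths of both sequences lie in $[Q/Z,QZ]$,
their terms are at most $Z$ in modulus, and $Y\le x^{8401\delta}$.

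For $q\in\cQ$, the product of the primes which divide $q$ exactly once exceeds
$x^{1/2-2\delta}$, and each of these primes is at most $x^\delta$. Hence this
product has a divisor $s$ with
$$
x^{8401\delta}\le s\le x^{8402\delta}\le Q^{10^{-8}}.
$$
Thus $\cQ\subseteq\cQ(Q,Y)$, and~\eqref{eq:f} follows from
Theorem~\ref{thm:bilin}. The proof is complete.

\section{Comments}

Our argument needs a divisor of $q$ to average over, and we do not
prove~\eqref{eq:EOS} for every large $q$. In particular, the case of prime
moduli remains open, even for almost all primes. The bound~\eqref{eq:main}
essentially counts the integers without a suitable divisor. Among the moduli in
$\cQ(Q,(\log Q)^B)$, with $B$ large in terms of $A$, the same proof leaves only
$O(Q(\log Q)^{-A})$ exceptions $q\in(Q/2,Q]$.

Matom\"aki and Ter\"av\"ainen~\cite{MT2} have shown that, for every $q$, the
M\"obius function takes both signs below $q^{2+o(1)}$ in each reduced class.
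Theorem~\ref{thm:primes} lowers this to $q^{2-\delta}$ outside a set of moduli
of upper density $O(\delta)$. One uses the products $p_1p_2$ and $p_0p_1p_2$,
where $p_0\ll\log q$ is the least prime not dividing $q$. In a given class only
$q^{o(1)}$ of these products have a repeated factor.

We have not tried to optimise the numerical constants. The value of $\delta_0$
is small mainly because of the length $\ell$ of the cycles, which in turn is
dictated by the saving in Lemma~\ref{lem:max}. Lemma~\ref{lem:key} is effective,
but the implied constants in Theorems~\ref{thm:primes} and~\ref{thm:smooth} are
not, as they rely on the Siegel--Walfisz theorem.

\end{document}
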